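\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\newcommand{\Op}{\mathop{\rm Op}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\title{Breakdown of the Hartree approximation about an unstable condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study $N$ confined bosons with a mean-field interaction, possibly of Coulomb type, condensed in a linearly unstable stationary state of the Hartree equation. We find the time at which the Hartree approximation fails, up to a bounded error, and the limiting dynamics at that time. The limit is a Gaussian mixture of Hartree solutions on the unstable manifold. This justifies the truncated Wigner approximation on that time scale.
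\end{abstract}

\section{Introduction}
The Hartree equation describes $N$ weakly interacting bosons on bounded time intervals as $N\to\infty$, see \cite{Hepp,Spohn}. For potentials up to the Coulomb singularity, the error in the one-particle density matrix is at most $Ce^{Ct}/N$, see \cite{RS,KP,CLS}. The fluctuations and higher corrections are understood at fixed times \cite{BKS,LNS,BPPS}, and bounds uniform in time hold in a dispersive regime \cite{DL}. Without dispersion, these estimates reach times $c\ln N$, with a constant $c$ that comes from Gronwall's inequality. They leave open whether the approximation really fails on this scale, exactly when it does, and what replaces it.

Physicists have long predicted the answers for an unstable condensate. The depletion should grow at twice the instability rate $\lambda$ and become macroscopic at a ``quantum break time'' close to $(2\lambda)^{-1}\ln N$, see \cite{CD,VA,Dvali}. The gas should then be described by the truncated Wigner approximation \cite{Steel,SLC}, in which one adds Gaussian noise of half a quantum per mode to the initial datum, solves the nonlinear equation, and averages.

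We prove both predictions for every linearly unstable stationary state of a confined gas. As far as we know, neither had been proved for the many-body Schr\"odinger equation. The closest rigorous results known to us are \cite{DR}, on the spreading of a semiclassical wave packet at a hyperbolic point in one dimension, and \cite{HN}, on the failure of the classical Vlasov limit in logarithmic time for specially constructed particle configurations.

The plan of the proof is taken from Bakhtin's analysis \cite{Bakhtin} of a small diffusion near an unstable equilibrium, which refines \cite{Kifer}. There the linearized dynamics turns the noise into one Gaussian amplitude in the most unstable direction. The linearization remains accurate up to a small macroscopic distance, and the deterministic flow then carries the amplitude along the unstable manifold. For us the noise is the quantum fluctuation of the initial state, of size $N^{-1/2}$. The difficulty is that \cite{Bakhtin}, like the instability arguments for PDE in \cite{GS}, controls the nonlinear error by stopping each trajectory before it becomes large. A quantum state has no trajectories. We replace the stopping time by the resolvent of a Lyapunov operator, evaluated at a point that moves at the rate of the instability. Weighted counting of excited particles is due to Pickl \cite{Pickl}. The new point is a weight that gives the exact growth rate.

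Section~\ref{sec:main} contains the setting and the theorem. We study the linearized dynamics in Section~\ref{sec:lin}, control the nonlinear error in Section~\ref{sec:err}, and prove the theorem in Section~\ref{sec:proof}. Several proofs are postponed to Section~\ref{sec:aux}.

\section{The setting and the main result}\label{sec:main}
Let $\Omega$ be a flat torus or $\R^d$, and let $\hs=L^2(\Omega)$, with inner product antilinear in the first argument. Let $h=-\Delta+V$, where $V\ge0$ is locally bounded and, if $\Omega=\R^d$, tends to infinity at infinity. Thus $h$ has compact resolvent. We put $\|f\|_*=\|(1+h)^{1/2}f\|$.

The pair potential $w$ is real and even, and satisfies $w^2\le C(1-\Delta)$. This includes bounded potentials and, by Hardy's inequality, Coulomb and Newton potentials in dimension three. It implies
\begin{equation}\label{eq:w}
\begin{gathered}
\sup_x\|w(\cdot-x)f\|\le C\|f\|_*,\qquad \|w*(fg)\|_\infty\le C\|f\|_*\|g\|,\\
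\|(w*\rho)f\|\le C\|\rho\|_{L^1}\|f\|_*.
\end{gathered}
\end{equation}
The Hamiltonian of $N\ge2$ bosons is the form sum
\[
H=\sum_{j=1}^N h_j+\frac1{N-1}\sum_{j<l}w(x_j-x_l)
\]
on the symmetric subspace of $\hs^{\otimes N}$. Throughout, $C$ and $c$ are positive constants independent of $N$ and of time.

We write the Hartree equation for rank-one projections $\gamma=\kb\varphi\varphi$:
\begin{equation}\label{eq:hartree}
i\dot\gamma=[h+w*\rho_\gamma,\gamma],\qquad \rho_\gamma=|\varphi|^2.
\end{equation}
We say that $\gamma$ has finite energy if $\|\gamma\|_*:=\|\varphi\|_*<\infty$. By \eqref{eq:w}, the nonlinearity is locally Lipschitz in $\|\cdot\|_*$. Conservation of mass and energy then gives a global flow $\Phi_t$, and $\sup_t\|\Phi_t\gamma\|_*$ is bounded in terms of $\|\gamma\|_*$. In the trace norm $\|\cdot\|_1$, \eqref{eq:w} also gives
\begin{equation}\label{eq:lip}
\|[w*\rho_\gamma,\gamma]-[w*\rho_{\gamma'},\gamma']\|_1\le C(\|\gamma\|_*+\|\gamma'\|_*)\|\gamma-\gamma'\|_1.
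\end{equation}
Hence $\Phi_t$ is Lipschitz on each of the compact sets $\{\|\gamma\|_*\le C\}$, locally uniformly in $t$.

Fix a stationary state, that is, a unit vector $u\in D(h)$ with
\[
h_uu=\mu u,\qquad h_u=h+w*|u|^2.
\]
Let $p=\kb uu$ and $q=1-p$. We regard $E=q\hs$ as a real Hilbert space with $(f,v)=\Re\langle f,v\rangle$, and adjoints of operators on $E$ refer to this product. Near $p$ we use the coordinate $y(\gamma)=q\gamma u\in E$. The linearization of \eqref{eq:hartree} is $\dot y=Ly$, where
\[
L=L_0+K,\qquad L_0=-i(h_u-\mu),\qquad Kv=-2iq\bigl[u\,\bigl(w*\Re(\bar uv)\bigr)\bigr].
\]
Here $L_0$ is skew-adjoint, and $K$ is Hilbert--Schmidt by \eqref{eq:w}. Our only assumption on $u$ is that it is \emph{linearly unstable}: the complexification of $L$ has an eigenvalue with positive real part.

By Duhamel's formula, $e^{tL}-e^{tL_0}$ is compact and norm-continuous in $t$. Therefore the spectrum of $L$ in each half-plane $\Re z\ge\epsilon>0$ consists of finitely many eigenvalues of finite multiplicity, and these determine the growth of $e^{tL}$, see \cite[Section IV.2]{EN}. Let $\lambda>0$ be their largest real part. Let $\Pi$ be the spectral projection for the eigenvalues with real part $\lambda$, and let $J+1$ be the size of their largest Jordan block. Put $\Pi'=1-\Pi$ and
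\[
\Lambda(t)=(1+t)^Je^{\lambda t}.
\]
For some $\lambda'\in(0,\lambda)$, all $t\ge0$ and all $\tau\in\R$,
\begin{equation}\label{eq:growth}
\begin{gathered}
\|e^{tL}\Pi'\|\le Ce^{\lambda't},\qquad \|e^{tL}\Pi\|\ge c\Lambda(t),\\
\|e^{\tau(L-\lambda)}\Pi\|\le C(1+|\tau|)^J.
\end{gathered}
\end{equation}
The ranges $E_+$ of $\Pi$ and $E_+^*$ of $\Pi^*$ are finite-dimensional subspaces of $D(h)$.

Fix $\beta$ with $\max(\lambda',\lambda/2)<\beta<\lambda$. A finite-energy solution $(\gamma_s)_{s\in\R}$ of \eqref{eq:hartree} \emph{emanates from $p$} if $\|\gamma_s-p\|_1=O(e^{\beta s})$ as $s\to-\infty$. These solutions form the strong unstable manifold.

\begin{lemma}\label{lm:manifold}
Every solution emanating from $p$ has an amplitude
\[
z=\lim_{s\to-\infty}e^{-sL}\Pi y(\gamma_s)\in E_+.
\]
Each $z\in E_+$ is the amplitude of exactly one such solution $\Gamma_s(z)$, and $\Gamma_s$ is a Borel function of $z$.
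\end{lemma}
The proof is in Section~\ref{sec:aux}.

Let $\Psi_t=e^{-itH}u^{\otimes N}$. We denote expectations in $\Psi_t$ by $\langle\cdot\rangle_t$, and its $k$-particle density matrix, of trace one, by $\gamma_N^{(k)}(t)$. The number of particles outside the condensate is $\Nc=\sum_jq_j$. The break time $T_N$ is defined by $\Lambda(T_N)=\sqrt N$, so that
\[
T_N=\frac{\ln N}{2\lambda}-\frac J\lambda\ln\ln N+O(1).
\]

Finally, fix any finite-dimensional real subspace of $E\cap D(h)$ that contains $E_+^*$. Let $\zeta$ be the centered Gaussian vector in this subspace with covariance $\frac14I$. This corresponds to half a quantum per complex mode. Let $\gamma^{N,\zeta}$ be the projection onto the span of $u+N^{-1/2}\zeta$.

\begin{theorem}\label{th:main}
Suppose that $u$ is linearly unstable. Then the following holds.
\begin{enumerate}
\item There are $c,C,s_0>0$ such that for all $N$,
\begin{align*}
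\langle\Nc+1\rangle_t&\le C\Lambda(t)^2\qquad\text{for all } t\ge0,\\
\langle\Nc+1\rangle_t&\ge c\Lambda(t)^2\qquad\text{for } 0\le t\le T_N-s_0.
\end{align*}
\item For every $k\ge1$ and $S\in\R$,
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T_N+S}\bigl\|\gamma_N^{(k)}(t)-\E\,(\Phi_t\gamma^{N,\zeta})^{\otimes k}\bigr\|_1=0.
\]
\item For every $s\in\R$, the largest eigenvalue of $\gamma_N^{(1)}(T_N+s)$ has upper limit strictly less than $1$.
\item If $L=\lambda I$ on $E_+$, then for all $k\ge1$ and $s\in\R$, in trace norm,
\[
\gamma_N^{(k)}\Bigl(\frac{\ln N}{2\lambda}+s\Bigr)\to\E\,\Gamma_s(\Pi\zeta)^{\otimes k}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The standard inequalities
\begin{equation}\label{eq:trace}
\langle\Nc\rangle_t/N\le\|\gamma_N^{(k)}(t)-p^{\otimes k}\|_1\le2\sqrt{k\langle\Nc\rangle_t/N}
\end{equation}
and Part 1 show that the Hartree approximation holds whenever $T_N-t\to\infty$. They also show that the exponential in the bound $Ce^{Ct}/N$ cannot be removed. By Part 3, no single wave function describes the gas at time $T_N+s$.
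\end{remark}

\begin{remark}\rm
Suppose that $E_+$ is spanned by one vector $v$. Then $\Pi\zeta=\sigma\xi v$ with $\sigma>0$ and $\xi$ standard Gaussian, and
\[
\Gamma_s(\Pi\zeta)=\Gamma_{s+\lambda^{-1}\ln(\sigma|\xi|)}\bigl((\sgn\xi)v\bigr).
\]
So the gas follows each branch of the unstable curve with probability $1/2$, with the same random delay as the diffusion in \cite{Bakhtin}.
\end{remark}

\begin{remark}\rm
On a torus of unit volume, take $V=0$ and $u\equiv1$. On the real and imaginary parts of a Fourier mode $\xi\ne0$, the operator $L$ acts by
\[
\begin{pmatrix}0&|\xi|^2\\-|\xi|^2-2\hat w(\xi)&0\end{pmatrix}.
\]
The gas is unstable if $|\xi|^2+2\hat w(\xi)<0$ for some $\xi\ne0$. In that case Part 4 applies, with $\lambda^2=\max_\xi\bigl(-|\xi|^4-2|\xi|^2\hat w(\xi)\bigr)$. This covers the modulational instability of an attractive gas. With $d=3$ and $\hat w(\xi)=-g/|\xi|^2$, it covers the Jeans instability of a self-gravitating one. Contact interactions and the Gross--Pitaevskii scaling are not covered.
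\end{remark}

\section{Linearization}\label{sec:lin}
The main result of this section is Lemma~\ref{lm:operator}, an operator version of a Lyapunov inequality for $L$.

An $N$-dependent operator has \emph{order} $\alpha\ge0$ if it changes $\Nc$ by a bounded amount and its norm on the eigenspace $\{\Nc=n\}$ is at most $C(n+1)^\alpha$. We write $\Op(\alpha)$ for such an operator. Orders add under multiplication, and
\begin{equation}\label{eq:order}
|\langle\psi',\Op(\alpha)\psi\rangle|\le C\|(\Nc+1)^{\alpha/2}\psi'\|\,\|(\Nc+1)^{\alpha/2}\psi\|.
\end{equation}
Since $\Nc\le N$, an operator $N^{-1/2}\Op(\alpha+\frac12)$ has order $\alpha$.

For a bounded operator $S$ on $\hs\otimes\hs$, put $\Sigma(S)=(N-1)^{-1}\sum_{j\ne l}S_{jl}$. Inserting $p+q$ on both sides of $S$ in both variables splits $S$ into sixteen blocks. The \emph{degree} of a block is its number of factors $q$. For symmetric $\psi,\psi'$ we have $\langle\psi',\Sigma(S)\psi\rangle=N\langle\psi',S_{12}\psi\rangle$ and
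\[
\|q_1\psi\|=\|(\Nc/N)^{1/2}\psi\|,\qquad\|q_1q_2\psi\|\le\|(\Nc/N)\psi\|.
\]
Hence a block $S$ of degree $r$ satisfies
\begin{equation}\label{eq:block}
\Sigma(S)=N^{1-r/2}\Op(r/2),
\end{equation}
with constant $C\|S\|$.

For $f\in E$ we define
\[
b(f)=N^{-1/2}\sum_j\kb uf_j,\qquad X(f)=\tfrac12\bigl(b(f)+b(f)^*\bigr).
\]
Thus $X(f)=N^{-1/2}\sum_j(a_f)_j$, where $a_f=\frac12(\kb uf+\kb fu)$. Notice that $\tr(a_f\gamma)=(f,y(\gamma))$ and $b(f)=X(f)+iX(if)$. For a unit vector $e\in E$, symmetry gives $\|b(e)\psi\|\le\sqrt N\,\|\kb ee_1\psi\|$. So
\begin{equation}\label{eq:b}
b(e)^*b(e)\le\sum_j\kb ee_j,\qquad[b(e),b(e)^*]=\frac1N\sum_j(p-\kb ee)_j\le1.
\end{equation}
In particular, $X(f)$ has order $1/2$ with constant $C\|f\|$.

For a symmetric kernel $\kappa'\in q\hs\otimes q\hs$, we put
\[
P(\kappa')=\Sigma\bigl(-i\kb{\kappa'}{u\otimes u}+i\kb{u\otimes u}{\kappa'}\bigr),\qquad
\pi_{\kappa'}(v)=2\Im\langle v\otimes v,\kappa'\rangle.
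\]
Let $\kappa=(q\otimes q)[w(x-x')u(x)u(x')]$. Direct computation gives
\begin{equation}\label{eq:K}
2(v,Kv)=\pi_\kappa(v),\qquad K^*f=2q\bigl[u\,\bigl(w*\Im(\bar fu)\bigr)\bigr].
\end{equation}

The operators $\Nc$ and $X(f)$, $f\in E\cap D(h)$, preserve the form domain of $H$. We compute their commutators with $H$ as forms. These commutators turn out to be bounded for each $N$, so the Heisenberg evolutions used below are strongly differentiable.

\begin{lemma}\label{lm:heis}
For $f\in E\cap D(h)$,
\begin{align*}
i[H,X(f)]&=X(L^*f)+N^{-1/2}R(f),\\
i[H,\Nc]&=P(\kappa)+N^{-1/2}\Op(3/2),
\end{align*}
where $R(f)$ has order $1$ with constant $C\|f\|_*$.
\end{lemma}
Proof. Let $W=w*|u|^2$ and
\[
\tilde w(x,x')=w(x-x')-W(x)-W(x')+\langle u,Wu\rangle.
\]
Then $p_1\tilde wp_1=p_2\tilde wp_2=0$, and up to a constant $H=\sum_j(h_u)_j+\frac12\Sigma(\tilde w)$. Since $i[h_u,a_f]=a_{L_0^*f}$, we get
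\[
i[H,X(f)]=X(L_0^*f)+N^{-1/2}\Sigma(S),\qquad S=i[\tilde w,a_f\otimes1].
\]
By \eqref{eq:w}, $\|S\|\le C\|f\|_*$. Also $p_2Sp_2=0$, so the only blocks of degree less than $2$ are $p_1q_2Sp_1p_2$ and its adjoint. Averaging $S$ over $u$ in the first variable gives multiplication by $w*\Im(\bar fu)$ plus a constant. By \eqref{eq:K}, the two blocks therefore add up to $p\otimes a_{K^*f}$. Now
\[
\Sigma(p\otimes a_{K^*f})=\sqrt N\,X(K^*f)-\Sigma(q\otimes a_{K^*f}).
\]
The last operator and all the remaining blocks have degree at least $2$. The first identity follows from \eqref{eq:block}.

Next, $i[H,\Nc]=\frac12\Sigma(i[\tilde w,q_1+q_2])$. Blocks of $\tilde w$ with equally many factors $q$ on the two sides drop out, and those of degree $1$ vanish. The blocks $q_1q_2\tilde wp_1p_2=\kb\kappa{u\otimes u}$ and its adjoint give $P(\kappa)$. The rest have degree $3$. They contain a factor $p$, so they are bounded by \eqref{eq:w}, and \eqref{eq:block} applies. \hfill$\square$

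\medskip
We call a quadratic form on $E$ \emph{admissible} if
\[
g(v)=c_g\|v\|^2+\sum_{a,b}g_{ab}(f_a,v)(f_b,v)
\]
with a finite real symmetric matrix $(g_{ab})$. We then put
\[
\hat g=c_g\Nc+\sum_{a,b}g_{ab}X(f_a)X(f_b).
\]
Since $X$ is real-linear and $\dim E=\infty$, the operator $\hat g$ depends only on $g$, and it does so linearly.

\begin{lemma}\label{lm:positive}
Let $F\subset E$ be a finite-dimensional complex subspace, let $Q$ be the orthogonal projection onto $E\ominus F$, and let $g_Q(v)=\|Qv\|^2$. Then
\begin{equation}\label{eq:NQ}
\Nc_Q:=\sum_jQ_j\le\hat g_Q+\tfrac12\dim_{\mathbb C}F.
\end{equation}
If $g\ge0$ is admissible, then $\hat g\ge-C$. If in addition $c_g=0$, then $\hat g\ge0$.
\end{lemma}
Proof. For a unit vector $e$, \eqref{eq:b} gives
\[
X(e)^2+X(ie)^2=\tfrac12\bigl(b(e)^*b(e)+b(e)b(e)^*\bigr)\le\sum_j\kb ee_j+\tfrac12.
\]
Summing over an orthonormal basis of $F$ yields \eqref{eq:NQ}.

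Given $g\ge0$, choose $F$ to contain all the $f_a$. Then $g(v)=c_gg_Q(v)+g(v-Qv)$ with $c_g\ge0$. The last term is a finite sum of squares $(f,v)^2$, so its quantization is nonnegative. \hfill$\square$

\medskip
The next lemma provides a Lyapunov form for the directions that grow more slowly than $e^{\lambda t}$. It is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lm:form}
There is an admissible form $m(v)=(2\lambda)^{-1}\|v\|^2+m_0(v)$, where $m_0$ has finite rank and its vectors $f_a$ lie in $D(h)$, such that
\[
m(v)\ge c\|\Pi'v\|^2,\qquad\dot m(v)\le2\lambda m(v)-\tfrac12\|\Pi'v\|^2.
\]
Here the dot denotes the derivative along $e^{tL}$, so that $\dot m=(2\lambda)^{-1}\pi_\kappa+\dot m_0$.
\end{lemma}

\begin{lemma}\label{lm:operator}
$i[H,\hat m]\le2\lambda\hat m+C+CN^{-1/2}(\Nc+1)^{3/2}$.
\end{lemma}
Proof. Lemma~\ref{lm:heis} gives
\[
i[H,\hat m]=(2\lambda)^{-1}P(\kappa)+\widehat{\dot m_0}+N^{-1/2}\Op(3/2).
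\]
Choose $F\supset E_+$ in Lemma~\ref{lm:positive} so large that $\kappa_1=(Q\otimes Q)\kappa$ has norm at most $\lambda/4$. The kernel $\kappa_0=\kappa-\kappa_1$ has finite rank. For $f,f'\in E$,
\[
\Sigma(\kb{f\otimes f'}{u\otimes u})=\frac N{N-1}\,b(f)^*b(f')^*,
\]
and the two factors commute. Hence $P(\kappa_0)=\hat\pi_{\kappa_0}+\Op(0)$.

The operator $\Sigma(\kb{\kappa_1}{u\otimes u})$ maps $\{\Nc_Q=n\}$ into $\{\Nc_Q=n+2\}$. Its norm there is at most $(n+2)\|\kappa_1\|$, by the argument for \eqref{eq:block}. Thus $P(\kappa_1)\le2\|\kappa_1\|(\Nc_Q+1)$. Using \eqref{eq:NQ} and \eqref{eq:order}, we obtain
\[
i[H,\hat m]\le\hat g+C+CN^{-1/2}(\Nc+1)^{3/2},\qquad
g=\frac{\pi_{\kappa_0}}{2\lambda}+\dot m_0+\frac{\|\kappa_1\|}\lambda g_Q.
\]
We have $|\pi_{\kappa_1}|\le2\|\kappa_1\|g_Q$. Also $g_Q(v)\le\|\Pi'v\|^2$, because $Q\Pi=0$. Therefore $g\le\dot m+\frac12g_Q\le2\lambda m$. It remains to apply Lemma~\ref{lm:positive} to $2\lambda m-g$. \hfill$\square$

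\section{The error of the linear approximation}\label{sec:err}
The last term in Lemma~\ref{lm:operator} is not small when $\Nc$ is comparable to $N$. Estimating it by $C(\Nc+1)$ would spoil the rate $2\lambda$. The following lemma, which is the upper bound in Part 1, avoids this loss.

\begin{lemma}\label{lm:upper}
$\langle\Nc+1\rangle_t\le C\Lambda(t)^2$ for all $t\ge0$.
\end{lemma}
Proof. Let $(f_a)$ be a basis of $E_+^*$. For $\tau\ge0$ put $\omega=(1+\tau)^J$ and
\[
M_\tau=\hat m+C_1+\sum_aX\bigl(e^{\tau(L^*-\lambda)}f_a\bigr)^2.
\]
We have $m(v)+\sum_a(f_a,v)^2\ge c\|v\|^2$. By Lemma~\ref{lm:positive}, we can therefore choose $C_1>0$ so that $\hat m+C_1\ge1$ and $M_0\ge c(\Nc+1)$. By \eqref{eq:growth},
\[
\sum_a\bigl(e^{\tau(L^*-\lambda)}f_a,v\bigr)^2\ge c\omega^{-2}\sum_a(f_a,v)^2.
\]
The last statement of Lemma~\ref{lm:positive} then gives
\begin{equation}\label{eq:coercive}
M_\tau\ge1,\qquad M_\tau\ge c\omega^{-2}(\Nc+1).
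\end{equation}
Moreover, $M_\tau$ has order $1$ with constant $C\omega^2$.

We need to square \eqref{eq:coercive}. With $D=(\Nc+1)^{1/2}$,
\[
\tfrac12(D^2M_\tau+M_\tau D^2)=DM_\tau D+\tfrac12[D,[D,M_\tau]].
\]
The double commutator multiplies the block of $M_\tau$ between $\{\Nc=n\}$ and $\{\Nc=n'\}$ by $(\sqrt{n+1}-\sqrt{n'+1})^2$. So its norm is at most $C\omega^2$. Consequently,
\[
c\omega^{-2}\|D^2\psi\|^2\le\|D^2\psi\|\,\|M_\tau\psi\|+C\omega^2\|\psi\|^2
\le C\omega^2\|D^2\psi\|\,\|M_\tau\psi\|,
\]
that is, $(\Nc+1)^2\le C\omega^8M_\tau^2$.

Lemmas~\ref{lm:heis} and~\ref{lm:operator} now give, for every $\eta>0$,
\begin{align}
i[H,M_\tau]-\partial_\tau M_\tau
&\le2\lambda M_\tau+C+C\omega^2N^{-1/2}(\Nc+1)^{3/2}\notag\\
&\le2\lambda M_\tau+C+C\omega^{10}\Bigl(\eta M_\tau+\frac{M_\tau^2}{\eta N}\Bigr).\label{eq:M}
\end{align}

Fix $t$. For $r\in[0,t]$ put
\[
\tau=t-r,\qquad\alpha=Ne^{-2\lambda\tau},\qquad Y=(M_\tau+\alpha)^{-1},\qquad\phi(r)=\langle M_\tau Y\rangle_r.
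\]
Since $M_\tau Y=1-\alpha Y$ and $d\alpha/dr=2\lambda\alpha$,
\[
\phi'(r)=\alpha\bigl\langle Y\bigl(i[H,M_\tau]-\partial_\tau M_\tau-2\lambda M_\tau\bigr)Y\bigr\rangle_r.
\]
Thus the leading term of \eqref{eq:M} cancels. We use \eqref{eq:M} with $\eta=\sqrt{\alpha/N}=e^{-\lambda\tau}$, together with
\[
\alpha Y^2\le1/\alpha,\qquad\alpha M_\tau Y^2\le M_\tau Y,\qquad M_\tau^2Y^2\le M_\tau Y.
\]
The result is
\[
\phi'(r)\le\frac CNe^{2\lambda\tau}+C(1+\tau)^{10J}e^{-\lambda\tau}\phi(r).
\]
The coefficient of $\phi$ is integrable over $\tau\in[0,\infty)$. As $\Nc\Psi_0=0$, we also have $\phi(0)\le e^{2\lambda t}\langle M_t\rangle_0/N\le C\Lambda(t)^2/N$. Gronwall's inequality yields
\[
\langle M_0(M_0+N)^{-1}\rangle_t=\phi(t)\le C\Lambda(t)^2/N.
\]
Finally, $M_0\le CN$, so $M_0(M_0+N)^{-1}\ge cM_0/N\ge c(\Nc+1)/N$. \hfill$\square$

\medskip
We can now show that the unstable components remain Gaussian until shortly before the break time.

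\begin{lemma}\label{lm:gauss}
Let $f\in E_+^*$, $0\le t\le T$, and $f_r=\Lambda(T)^{-1}e^{(T-r)L^*}f$. Then
\[
\Bigl|\langle e^{iX(f_t)}\rangle_t-e^{-\|f_0\|^2/8}\Bigr|
\le C_f\Bigl(\frac1N+\frac{\Lambda(T)}{\sqrt N}\,e^{-\lambda(T-t)/2}\Bigr),
\]
where $C_f$ is bounded on bounded sets of $f$.
\end{lemma}
Proof. For $r\in[0,T]$ we have $\|f_r\|_*\le C_f\Lambda(T-r)/\Lambda(T)\le C_f$. The commutator $i[\Nc,X(f_r)]$ has order $1/2$. So Gronwall's inequality gives
\[
e^{-i\sigma X(f_r)}(\Nc+1)e^{i\sigma X(f_r)}\le C_f(\Nc+1),\qquad|\sigma|\le1.
\]
By Lemma~\ref{lm:heis}, the derivative of $e^{irH}X(f_r)e^{-irH}$ is $N^{-1/2}e^{irH}R(f_r)e^{-irH}$. Therefore
\[
\frac d{dr}\langle e^{iX(f_r)}\rangle_r
=\frac i{\sqrt N}\int_0^1\bigl\langle e^{-i\sigma X(f_r)}\Psi_r,\ R(f_r)e^{i(1-\sigma)X(f_r)}\Psi_r\bigr\rangle\,d\sigma.
\]
By \eqref{eq:order} and Lemma~\ref{lm:upper}, its modulus is at most
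\[
\frac{C_f}{\sqrt N}\frac{\Lambda(T-r)}{\Lambda(T)}\Lambda(r)^2
\le C_f\frac{\Lambda(T)}{\sqrt N}(1+T-r)^Je^{-\lambda(T-r)},
\]
where we used $\Lambda(r)\le\Lambda(T)e^{-\lambda(T-r)}$. Integrating over $[0,t]$ gives the second error term.

In the state $u$, the observable $a_{f_0}$ takes the values $\pm\|f_0\|/2$ with equal probabilities. Hence
\[
\langle e^{iX(f_0)}\rangle_0=\cos^N\Bigl(\frac{\|f_0\|}{2\sqrt N}\Bigr)=e^{-\|f_0\|^2/8}+O(1/N),
\]
which gives the first error term. \hfill$\square$

\section{Proof of the main result}\label{sec:main_proof}\label{sec:proof}
We need two more statements, both proved in Section~\ref{sec:aux}. The first says that on bounded time intervals the gas follows some random Hartree solution. Results of this kind are known, see \cite{AN,AL}, and our proof follows their approach.

\begin{lemma}\label{lm:mixture}
Every sequence of values of $N$ tending to infinity has a subsequence with the following property. There is a random finite-energy solution $(\gamma_s)_{s\in\R}$ of \eqref{eq:hartree} such that, for every $k$,
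\[
\gamma_N^{(k)}(T_N+s)\to\E\,\gamma_s^{\otimes k}
\]
in trace norm, locally uniformly in $s$.
\end{lemma}

The second statement concerns Hartree solutions that start near $p$.

\begin{lemma}\label{lm:approach}
Let $s_n\to-\infty$, and let $\xi_n\in E$ be bounded in $\|\cdot\|_*$. Put $\ell_n(s)=e^{(s-s_n)L}\xi_n$. Suppose that $\|\ell_n(s)\|\le Ce^{\beta s}$ on $[s_n,0]$, and that $\ell_n(s)\to e^{sL}z$ for every $s$, where $z\in E_+$. Let $\gamma^n$ be the solution of \eqref{eq:hartree} that equals the projection onto the span of $u+\xi_n$ at time $s_n$. Then $\gamma^n_s\to\Gamma_s(z)$ locally uniformly in $s$. Moreover, there are $s_*$ and $C'$ such that $\|\gamma^n_s-p\|_1\le C'e^{\beta s}$ on $[s_n,s_*]$ for all large $n$.
\end{lemma}

Proof of Theorem~\ref{th:main}. The upper bound in Part 1 is Lemma~\ref{lm:upper}. For the lower bound, use \eqref{eq:growth} to choose a unit vector $f\in E_+^*$ with $\|e^{tL^*}f\|\ge c\Lambda(t)$. We apply Lemma~\ref{lm:gauss} with $T=t$. If $t\le T_N-s_0$, then $\Lambda(t)\le e^{-\lambda s_0}\sqrt N$, so the error is at most $Ce^{-\lambda s_0}$. For large $s_0$ we get
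\[
c\le1-\Re\langle e^{iX(f)/\Lambda(t)}\rangle_t\le\frac{\langle X(f)^2\rangle_t}{2\Lambda(t)^2}\le\frac{C\langle\Nc+1\rangle_t}{\Lambda(t)^2}.
\]
This completes Part 1.

By \eqref{eq:growth}, the operators $G_N=N^{-1/2}e^{T_NL}\Pi$ have norms bounded above and below. They lie in a fixed finite-dimensional space. Given any sequence of values of $N$, we pass to a subsequence along which $G_N\to G\ne0$ and the conclusion of Lemma~\ref{lm:mixture} holds. We now identify the law of $(\gamma_s)$.

For $s\le0$, Lemma~\ref{lm:upper} gives
\[
\E\|\gamma_s-p\|_1^2=4\,\E\tr(q\gamma_s)=4\lim_N\langle\Nc\rangle_{T_N+s}/N\le Ce^{2\lambda s}.
\]
So $\sum_{n\ge1}e^{2\beta n}\|\gamma_{-n}-p\|_1^2<\infty$ almost surely. The Lipschitz property of the flow extends the resulting bound to non-integer times. Thus $\gamma$ emanates from $p$ almost surely. By Lemma~\ref{lm:manifold}, $\gamma_s=\Gamma_s(z)$ with a random amplitude $z$.

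Next, fix $f\in E_+^*$ and $s<0$, and apply Lemma~\ref{lm:gauss} with $T=T_N$ and $t=T_N+s$. Then $f_0=G_N^*f$, and
\[
X(f_t)=\frac1N\sum_j(a_g)_j,\qquad g=e^{-sL^*}f.
\]
This observable is bounded uniformly in $N$. Its $k$-th moment equals $\tr(a_g^{\otimes k}\gamma_N^{(k)}(t))+O(1/N)$, which converges to $\E(g,y(\gamma_s))^k$. Hence
\[
\Bigl|\E\exp\bigl(i(f,e^{-sL}\Pi y(\gamma_s))\bigr)-e^{-\|G^*f\|^2/8}\Bigr|\le C_fe^{\lambda s/2}.
\]
Letting $s\to-\infty$, we find $\E e^{i(f,z)}=e^{-\|G^*f\|^2/8}$. Since $G^*f\in E_+^*$, this is also the characteristic function of $G\zeta$. The functionals $(f,\cdot)$ with $f\in E_+^*$ separate the points of $E_+$, so $z$ and $G\zeta$ have the same law. We have proved that along the subsequence, locally uniformly in $s$,
\begin{equation}\label{eq:limit}
\gamma_N^{(k)}(T_N+s)\to\E\,\Gamma_s(G\zeta)^{\otimes k}.
\end{equation}

If $L=\lambda I$ on $E_+$, then $T_N=(2\lambda)^{-1}\ln N$ and $G_N=\Pi$ for all $N$. Part 4 follows.

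The vector $G\zeta$ is not almost surely constant, and $z\mapsto\Gamma_s(z)$ is injective. So $\E\,\Gamma_s(G\zeta)$ is a nontrivial average of rank-one projections. Its largest eigenvalue is therefore less than $1$. Since every sequence has a subsequence satisfying \eqref{eq:limit}, Part 3 follows.

For Part 2, fix $\zeta$ and apply Lemma~\ref{lm:approach} along the same subsequence, with initial times $-T_N$ and vectors $N^{-1/2}\zeta$. For $-T_N\le s\le0$, \eqref{eq:growth} gives
\[
\|N^{-1/2}e^{(T_N+s)L}\zeta\|\le C\|\zeta\|e^{\lambda s}.
\]
For each fixed $s$ these vectors converge to $e^{sL}G\zeta$, because $e^{\lambda'T_N}/\sqrt N\to0$. Hence $\Phi_{T_N+s}\gamma^{N,\zeta}\to\Gamma_s(G\zeta)$ locally uniformly in $s$. Bounded convergence and \eqref{eq:limit} prove Part 2 on each interval $[T_N-S',T_N+S]$.

On $[0,T_N-S']$, both operators in Part 2 are close to $p^{\otimes k}$, with an error whose upper limit in $N$ tends to $0$ as $S'\to\infty$. For the first operator this follows from \eqref{eq:trace} and Lemma~\ref{lm:upper}. For the second it follows from the last statement of Lemma~\ref{lm:approach} and bounded convergence. Thus Part 2 holds along a subsequence of every sequence, which proves it. \hfill$\square$

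\section{Auxiliary lemmas}\label{sec:aux}
Proof of Lemma~\ref{lm:form}. Define a symmetric operator $B$ on $E$ by
\[
(Bv,v)=\int_0^\infty e^{-2\lambda t}\|e^{tL}\Pi'v\|^2\,dt.
\]
The integral converges by \eqref{eq:growth}. Since $e^{tL}$ is a group, $(Bv,v)\ge c\|\Pi'v\|^2$. For $v\in D(L)$, integration by parts gives
\begin{equation}\label{eq:lyap}
2(Bv,Lv)=2\lambda(Bv,v)-\|\Pi'v\|^2.
\end{equation}
The operator $e^{tL}\Pi'-e^{tL_0}$ is compact and norm-continuous in $t$. Therefore $B=(2\lambda)^{-1}I+B'$ with $B'$ compact. Using $(v,L_0v)=0$, we rewrite \eqref{eq:lyap} as
\[
2(B'v,L_0v)=2\lambda(B'v,v)+\|v\|^2-\|\Pi'v\|^2-2(Bv,Kv)=:(B''v,v).
\]
The symmetric operator $B''$ is compact too.

Let $\chi_n\uparrow I$ be finite-rank spectral projections of $h_u$ on $E$. Put $B_n=(2\lambda)^{-1}I+\chi_nB'\chi_n$. Since $\chi_n$ commutes with $L_0$,
\[
2(B_nv,Lv)=(B''\chi_nv,\chi_nv)+2(B_nv,Kv).
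\]
By compactness, $B_n\to B$ and $\chi_nB''\chi_n\to B''$ in norm. So \eqref{eq:lyap} holds with $B_n$ in place of $B$, up to an error $\epsilon_n\|v\|^2$ with $\epsilon_n\to0$.

For large $n$, the form $m(v)=(B_n\Pi'v,\Pi'v)$ therefore satisfies both inequalities, because $\Pi'$ commutes with $L$. It differs from $(2\lambda)^{-1}\|v\|^2$ by a form of finite rank. The vectors of that form lie in the span of the ranges of $\Pi$, $\Pi^*$ and $\chi_n$, and hence in $D(h)$. \hfill$\square$

\medskip
Proof of Lemmas~\ref{lm:manifold} and~\ref{lm:approach}. We first write \eqref{eq:hartree} in the coordinate $y$. If $\tr(q\gamma)\le1/4$, we can take $\varphi=\sqrt{1-\|v\|^2}\,u+v$ with $v\in E$ and $\|v\|\le1/2$. Then $y=\sqrt{1-\|v\|^2}\,v$. On this set, the distances between two states measured in $y$, $v$, $\varphi$ and $\gamma$ are comparable. Put $U=w*(\rho_\gamma-|u|^2)$ and note that
\[
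\rho_\gamma-|u|^2=2\Re(\bar uy)+|v|^2-\|v\|^2|u|^2.
\]
Applying $q(\cdot)u$ to \eqref{eq:hartree}, we obtain $\dot y=Ly+\mathcal F(\gamma)$ in the integral sense, where
\[
\mathcal F(\gamma)=-iq\Bigl(\bigl(w*(|v|^2-\|v\|^2|u|^2)\bigr)u+[U,\gamma-p]u\Bigr).
\]
For two such states with bounded norms $\|\cdot\|_*$, \eqref{eq:w} gives $\|U-U'\|_\infty\le C\|y-y'\|$ and then
\begin{equation}\label{eq:F}
\|\mathcal F(\gamma)-\mathcal F(\gamma')\|\le C(\|y\|+\|y'\|)\|y-y'\|,\qquad\mathcal F(p)=0.
\end{equation}
Here and in the rest of this proof, $C$ depends on the energy bound. Since $2\beta>\lambda$, we also have
\begin{equation}\label{eq:int}
\int_{-\infty}^s\Lambda(s-r)e^{2\beta r}\,dr=Ce^{2\beta s}.
\end{equation}

Suppose that $\gamma$ emanates from $p$. The derivative of $e^{-sL}\Pi y_s$ is $O(\Lambda(-s)e^{2\beta s})$ as $s\to-\infty$, so the amplitude $z$ exists. As $\beta>\lambda'$, we have $e^{(s-r)L}\Pi'y_r\to0$ when $r\to-\infty$. Thus, for very negative $s$,
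\[
y_s=e^{sL}z+\int_{-\infty}^se^{(s-r)L}\mathcal F(\gamma_r)\,dr.
\]
For two such solutions with the same amplitude, let $\delta(s)=\sup_{r\le s}e^{-\beta r}\|y_r-y'_r\|$. By \eqref{eq:F} and \eqref{eq:int}, $\delta(s)\le Ce^{\beta s}\delta(s)$. So the solutions agree for very negative $s$, and hence for all $s$. This proves uniqueness.

Now consider the solutions $\gamma^n$ of Lemma~\ref{lm:approach}. Their norms $\|\cdot\|_*$ are bounded uniformly in $n$ and $s$, and $y^n_{s_n}=\xi_n/(1+\|\xi_n\|^2)$. Let $\|\ell_n(s)\|\le C_2e^{\beta s}$ on $[s_n,0]$. As long as $\|y^n_r\|\le2C_2e^{\beta r}$ and $\tr(q\gamma^n_r)\le1/4$ on $[s_n,s]$, Duhamel's formula, \eqref{eq:F} and \eqref{eq:int} give
\begin{equation}\label{eq:boot}
\Bigl\|y^n_s-\frac{\ell_n(s)}{1+\|\xi_n\|^2}\Bigr\|\le C_3e^{2\beta s}.
\end{equation}
Choose $s_*\le0$ with $C_3e^{\beta s_*}<C_2$ and $2C_2e^{\beta s_*}<1/4$. Since $\|y\|^2=\tr(q\gamma)\tr(p\gamma)$, continuity shows that neither condition can fail before $s_*$. This proves the last statement of Lemma~\ref{lm:approach}.

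The points $\gamma^n_{s_*}$ lie in a compact set on which the flow is Lipschitz. So every subsequence of $(\gamma^n)$ has a further subsequence converging locally uniformly to a finite-energy solution. By \eqref{eq:boot}, the limit emanates from $p$ and satisfies $y_s=e^{sL}z+O(e^{2\beta s})$. Its amplitude is therefore $z$. By uniqueness, the whole sequence converges.

The choice $\xi_n=e^{s_nL}z$ satisfies the hypotheses of Lemma~\ref{lm:approach}. It shows that $\Gamma_s(z)$ exists for every $z\in E_+$, and that it is a pointwise limit of continuous functions of $z$. \hfill$\square$

\medskip
Proof of Lemma~\ref{lm:mixture}. We use two published results.

The first is the quantum de Finetti theorem, see \cite{HM} and \cite[Section 2]{LNR}. If the density matrices of a sequence of bosonic states converge in trace norm for every $k$ as $N\to\infty$, then their limits are $\int\gamma^{\otimes k}\,\nu(d\gamma)$ for a unique probability measure $\nu$ on rank-one projections.

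The second is the superposition principle in $\R^\infty$, see \cite[Theorem 7.1]{AT}. Let a weakly continuous family of probability measures on a compact time interval solve the continuity equation, tested on smooth cylindrical functions, for a Borel vector field with integrable components. Then these measures are the time marginals of a random curve whose coordinates are absolutely continuous and solve the corresponding differential equation.

Since $w$ is infinitesimally form-bounded, conservation of energy gives $\tr(h\gamma_N^{(1)}(t))\le C$. For each $k$, all the $\gamma_N^{(k)}(t)$ therefore lie in one compact set of trace-class operators.

Let $(A_a)$ enumerate the self-adjoint matrix units in an eigenbasis of $h$. Put $x_a(\gamma)=\tr(A_a\gamma)$ and $\bar A_a=N^{-1}\sum_j(A_a)_j$. Then
\[
i[H,\bar A_a]=\frac1N\sum_j\bigl(i[h,A_a]\bigr)_j+\frac1N\Sigma\bigl(i[w_{12},A_a\otimes1]\bigr).
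\]
By \eqref{eq:w}, this is an average of bounded one-body and two-body operators. Thus $\langle\bar A_{a_1}\cdots\bar A_{a_k}\rangle_t$ is Lipschitz in $t$, uniformly in $N$. It differs by $O(1/N)$ from $\tr(A_{a_1}\otimes\dots\otimes A_{a_k}\,\gamma_N^{(k)}(t))$, and these functionals separate points. By the Arzel\`a--Ascoli and de Finetti theorems, along a subsequence,
\[
\gamma_N^{(k)}(T_N+s)\to\int\gamma^{\otimes k}\,\nu_s(d\gamma)
\]
in trace norm, locally uniformly in $s$. Lower semicontinuity gives $\int\|\gamma\|_*^2\,\nu_s(d\gamma)\le C$.

We apply the Leibniz rule to $\langle\bar A_{a_1}\cdots\bar A_{a_k}\rangle_t$, integrate in time, and pass to the limit. For every polynomial $\theta$ in the coordinates $x_a$, this yields
\[
\frac d{ds}\int\theta\,d\nu_s=\int\sum_a\frac{\partial\theta}{\partial x_a}\,V_a\,d\nu_s,
\]
where
\[
V_a(\gamma)=\tr\bigl(i[h,A_a]\gamma\bigr)+\tr\bigl(i[w_{12},A_a\otimes1]\,\gamma\otimes\gamma\bigr).
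\]
Each $x_a$ and each $V_a$ is bounded, so the identity extends to smooth cylindrical functions. If $\gamma$ has finite energy, then $V_a(\gamma)=\tr(i[h+w*\rho_\gamma,A_a]\gamma)$.

On any interval $[s_1,s_2]$, the superposition principle now provides a random curve $\gamma_s$ with marginals $\nu_s$ whose matrix elements solve \eqref{eq:hartree}. Almost surely, $\gamma_{s_1}$ has finite energy and $\int_{s_1}^{s_2}\|\gamma_s\|_*^2\,ds<\infty$. Hence the curve satisfies the Duhamel form of \eqref{eq:hartree} in trace norm. By \eqref{eq:lip} and Gronwall's inequality, $\gamma_s=\Phi_{s-s_1}\gamma_{s_1}$. So $\nu_{s_2}$ is the image of $\nu_{s_1}$ under $\Phi_{s_2-s_1}$. Since $\Phi$ is a group, the random solution $\Phi_s\gamma_0$, with $\gamma_0$ distributed according to $\nu_0$, has the required marginals for all $s\in\R$. \hfill$\square$

\end{document}
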